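\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathrm{cost}}

\title{Interaction Is Necessary for Learning Halfspaces\\ under a Known Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear classifiers are often trained from data that can be reached only through privatized messages, short messages or approximate averages, and each round of such access is slow. When the distribution of the covariates is known, one round suffices for halfspaces with a large margin, and the existing lower bounds for general halfspaces do not apply. This paper shows that complete knowledge of the distribution does not remove the need for interaction. We give one explicit distribution on $\{0,1\}^d$ under which every learner of polynomial cost needs $d^{\Omega(1)}$ rounds, even to reach error $0.49$. The bound holds for statistical queries, fully interactive local privacy and bounded communication. Conversely, $O(d)$ rounds suffice for any constant error under every known distribution. For a single round and error $1/d$, we prove a quasi-polynomial lower bound on the cost. The proofs rest on pairs of halfspaces that disagree on most points, yet are indistinguishable by any prescribed polynomial family of statistics.
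\end{abstract}

\noindent{\it Keywords:} Distribution-specific learning; halfspace; local differential privacy; round complexity; statistical query

\section{Introduction}

In many applications, labelled data stay with the people who generate them. A server collects privatized reports from browsers \citep{erlingsson2014}, receives a few bits from each sensor, or asks for approximate averages such as gradients. It may adapt its requests to earlier replies, but each adaptation costs a round of communication, so the number of rounds is a central resource \citep{smith2017}. Unlabelled data, by contrast, are often public and plentiful. This raises the question of whether knowing the distribution of the covariates can take the place of interaction.

For halfspaces with a large margin, it can. \citet{dagan2020} showed that one round requires exponentially many users when the distribution is unknown, whereas \citet{daniely2019} showed that polynomially many suffice under every known distribution. \citet{su2022} studied the problem without a margin, using public unlabelled data and regularity assumptions on the distribution. The remaining case is that of general halfspaces under a general known distribution. The lower bounds of \citet{daniely2019} and \citet{dagan2020} leave it open, because their hard distributions vary with the target and are not available when the labels are queried. We know of no superpolynomial lower bound for this case, even for one round.

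We settle this case. We construct a distribution on $\{0,1\}^d$, which does not depend on the target and is given to the learner in full, under which polynomial cost forces $d^{\Omega(1)}$ rounds. The learner may be randomized, improper and computationally unbounded. We also show that $O\{d\log(2/\alpha)\}$ rounds always suffice for error $\alpha$. The number of rounds needed under the worst known distribution is therefore $d^{\Theta(1)}$. The lower bound applies a fortiori to an unknown distribution, for which \citet{dagan2020} asked whether a small number of rounds is enough.

The closest earlier lower bound under a fixed distribution is that of \citet{kasiviswanathan2011}. It concerns one round and an artificial class, in which a parity function masks part of the target. We borrow the idea of masking. The difficulty is that a halfspace cannot serve as a mask: under a fixed distribution, every halfspace is correlated with one of polynomially many known functions \citep{forster2002,sherstov2008}. Our masks are instead differences of two halfspaces. To build them we combine several known tools: inner products with binary weights \citep{goldmann1992}, interpolation on the typical values of a sum \citep{aspnes1994,daniely2016,alman2017}, and the pigeonhole argument for the Prouhet--Tarry--Escott problem \citep{borwein1999,alpers2007}. The use of vanishing moments to hide a function is also well established \citep{sherstov2011,diakonikolas2017,dagan2020}. The new ingredient is a mask with values in $\{-1,0,1\}$ whose spectral norm is an arbitrarily large negative power of the dimension needed to represent it.

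We write $\sgn(y)=1$ for $y\ge0$ and $\sgn(y)=-1$ otherwise. For a multi-index $a$, let $|a|=\sum_i a_i$. Given a distribution $\mu$, let $\langle\phi,\psi\rangle=\E_{X\sim\mu}\{\phi(X)\psi(X)\}$. For a complex function $H(s,z)$ on a product of two finite sets, let
\[
\|H\|=\sup\big\{|\E\, \phi(s)H(s,z)\psi(z)|:\ \E|\phi(s)|^2\le1,\ \E|\psi(z)|^2\le1\big\},
\]
where $s$ and $z$ are independent and uniform. This normalized spectral norm is at most $\sup|H|$ and is multiplicative under tensor products. Logarithms are natural unless a base is shown.

\section{Model and Methods}

\subsection{Model}

Let $\mu$ be a known distribution on $\{0,1\}^d$. An example is a pair $(X,Y)$ with $X\sim\mu$ and $Y=f(X)$, where $f(x)=\sgn(\beta_0+\beta^\top x)$ is an unknown halfspace. After $R$ rounds, a learner outputs an arbitrary function $\hat f:\{0,1\}^d\to\{-1,1\}$. We consider two kinds of learners.

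A \emph{query learner} \citep{kearns1998} submits in each round at most $Q$ functions $\phi(x,y)$ with values in $[-1,1]$, chosen using the answers from earlier rounds. For each function it receives a number within $\tau$ of $\E\phi(X,Y)$. Its cost is $Q/\tau$.

A \emph{protocol} involves $N$ users, each holding one independent example. In round $r$, the transcript of earlier rounds and the public randomness determine which users speak and which channels they use. A speaking user $i$ with example $\xi$ sends a message $\zeta$ from a finite alphabet with probability $C_{ir}(\zeta\mid\xi)$. A silent user sends an empty message with probability one. The likelihood of the first $r$ messages of user $i$ is
\[
L_{ir}(\xi)=\prod_{j=1}^r C_{ij}(\zeta_{ij}\mid\xi),\qquad L_{i0}\equiv1.
\]
The cost of the protocol is $N\Lambda$, where $\Lambda$ satisfies the following condition.

\begin{condition}\label{cond}
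For every possible transcript of the first $r-1$ rounds and every user $i$ who speaks in round $r$,
\[
\sum_\zeta\max_\xi\{L_{i,r-1}(\xi)C_{ir}(\zeta\mid\xi)\}\le\Lambda\min_\xi L_{i,r-1}(\xi).
\]
\end{condition}

The \emph{risk} of a learner is the supremum of $\E\,\mu(\hat f\ne f)$ over all halfspaces $f$ and, for a query learner, over all valid ways of answering its queries.

\begin{remark}[Privacy and communication]
If the whole transcript is $\varepsilon$-locally private, then $L_{ir}(\xi)\le e^\varepsilon L_{ir}(\xi_0)$ for all $\xi$ and $\xi_0$. Taking $\xi_0$ to minimize $L_{i,r-1}$ and summing over the last message gives Condition~\ref{cond} with $\Lambda=e^\varepsilon$. Users may speak in many rounds. Such fully interactive protocols can be more powerful than statistical queries \citep{joseph2020}, so we treat them directly. If each user instead speaks once and sends $b$ bits, with no privacy requirement, the condition holds with $\Lambda=2^b$.
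\end{remark}

\subsection{Estimation}\label{sec:est}

The learner for the upper bound uses the following decomposition, which goes back to \citet{forster2002}.

\begin{lemma}[\citealp{hopkins2020,diakonikolas2021}]\label{lem:forster}
Let $\nu$ be a finitely supported distribution on $\mathbb R^n\setminus\{0\}$. There are a subspace $V$ of dimension $\kappa\ge1$ with $\nu(V)\ge\kappa/n$, and a linear bijection $A:V\to\mathbb R^\kappa$, such that $v=Ax/\|Ax\|_2$ satisfies $\E_\nu(vv^\top\mid x\in V)\succeq I_\kappa/(2\kappa)$.
\end{lemma}

Fix a target error $\alpha\in(0,1)$. Let $\mathcal U$ be the set of points not yet classified, initially the whole cube. While $\mu(\mathcal U)>\alpha/2$, the learner performs the following round.
\begin{enumerate}
\item Apply Lemma~\ref{lem:forster} to the law of $(1,X)$ given $X\in\mathcal U$. Let $\mathcal W=\{x\in\mathcal U:(1,x)\in V\}$, and let $v(x)$ be the resulting unit vector for $x\in\mathcal W$.
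\item Query the $\kappa$ coordinates of $\E\{Yv(X)1_{\mathcal W}(X)\}$.
\item Choose a unit vector $\beta'$ such that, for $f'(x)=\sgn\{\beta'^\top v(x)\}$, each coordinate of $\E(f'v1_{\mathcal W})$ is within $\tau$ of the answer received.
\item Set $\hat f=f'$ on $\mathcal C=\{x\in\mathcal W:|\beta'^\top v(x)|\ge(4\kappa)^{-1/2}\}$, and remove $\mathcal C$ from $\mathcal U$.
\end{enumerate}
Any points left at the end are classified arbitrarily. This method combines the peeling scheme of the papers just cited with the uniqueness argument of \citet{chow1961}.

\subsection{A Hard Distribution}\label{sec:design}

For integers $B\ge16$ and $u\ge8$, set
\begin{equation}\label{eq:par}
\begin{gathered}
w=2^u,\qquad k=2u,\qquad t=kw,\qquad \ell=12Bw,\\
p=(\ell+1)^{-Bk},\qquad \theta=\frac1{8B4^B}.
\end{gathered}
\end{equation}
A \emph{cell} consists of $kB\ell=12B^2t$ independent fair bits. Take $m$ \emph{levels}, each made of $G$ cells, with all cells independent. List every product of between $1$ and $7t$ distinct bits that lie in one cell, or in two cells of consecutive levels. Let $\mathcal D(B,u,m,G)$ be the joint law of these products. Its dimension is at most
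\begin{equation}\label{eq:dim}
mG^2(24eB^2/7)^{7t}\le mG^2(10B^2)^{7t}.
\end{equation}

To obtain one distribution for all our results, take $\lfloor\sqrt d\rfloor$ disjoint groups of $\lfloor\sqrt d\rfloor$ coordinates and fill them independently, as follows.
\begin{itemize}
\item For $B\ge16$, group $B$ has law $\mathcal D(B,u,m,G)$. Here $u$ is the largest integer with $B^{21t}\le\lfloor\sqrt d\rfloor$, and $m=\lfloor e^{\theta t}\rfloor$ and $G=Bt/p$.
\item Group $1$ has law $\mathcal D(B,u,1,1)$. Here $\lambda=\log_2d$, $B=\lfloor\lambda/\{20(\log_2\lambda)^2\}\rfloor$, and $u$ is the largest integer with $t\le\lambda/(30\log_2\lambda)$.
\end{itemize}
A group is filled with zeros if its parameters are out of range or its vector does not fit. All unused coordinates are also zero. We denote the resulting distribution on $\{0,1\}^d$ by $\mu_d$.

\section{Theoretical Properties}

\subsection{Number of Rounds}

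\begin{theorem}[upper bound]\label{thm:upper}
Let $\mu$ be any distribution on $\{0,1\}^d$. Set $R=\lceil4(d+1)\log(2/\alpha)\rceil$ and $\tau=\alpha/\{4(d+1)R\}$. The learner of Section~\ref{sec:est} uses at most $R$ rounds of at most $d+1$ queries each, and has risk at most $\alpha$.
\end{theorem}

Statistical queries can be answered by polynomially many locally private users without adding rounds \citep{kasiviswanathan2011}, so the same number of rounds suffices under local privacy. Our main result shows that a polynomial number of rounds cannot be avoided.

\begin{theorem}[lower bound]\label{thm:lower}
For every $K\ge2$ there is $c=c(K)>0$ such that the following holds for all sufficiently large $d$. Under $\mu_d$, every query learner or protocol with cost at most $d^K$ and at most $d^c$ rounds has risk at least
\[
\frac12-d^{-c}.
\]
One may take $c(K)=\exp\{-O(K\log K)\}$.
\end{theorem}

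\begin{remark}[The level of error]
The term $d^{-c}$ cannot be made superpolynomially small for all $K$. Halfspaces have polynomial statistical query dimension under every distribution \citep{sherstov2008}. Hence, when the distribution is known, one round of polynomial cost achieves an inverse polynomial advantage over random guessing \citep{blum1994,kasiviswanathan2011}.
\end{remark}

\begin{remark}[Outline of the proof]
Each level has a secret key. The key determines a rare event, which we call overflow, and a sign, which we call the mask. The label is the mask of the level just before the first overflow. A query can detect the overflow at the first level, and may thereby reveal the first key. The overflow at each later level is multiplied by the preceding mask, so it stays hidden until the preceding key is known. Each round therefore reveals at most one key.
\end{remark}

\subsection{Non-interactive Learning}

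Under the uniform distribution on the cube, a halfspace is stably determined by its $d+1$ Chow parameters \citep{chow1961,de2014}. Under $\mu_d$, no polynomial family of statistics has this property.

\begin{corollary}\label{cor}
For every $K\ge2$ there is $c>0$ such that the following holds for all sufficiently large $d$. For any family $\Phi$ of at most $d^K$ functions from $\{0,1\}^d$ to $[-1,1]$, there are halfspaces $f_+$ and $f_-$ such that, under $\mu_d$,
\[
\mu_d(f_+\ne f_-)\ge1-d^{-c},\qquad \max_{\phi\in\Phi}|\langle\phi,f_+-f_-\rangle|\le d^{-K}.
\]
\end{corollary}

When the target error is small, the cost of a single round is at least quasi-polynomial.

\begin{theorem}[one round]\label{thm:one}
There is an absolute constant $c>0$ such that, for all sufficiently large $d$, every one-round query learner or protocol with risk at most $1/d$ under $\mu_d$ has cost at least
\[
\exp\{c(\log d)^2/(\log\log d)^3\}.
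\]
\end{theorem}

\section{Discussions}

Theorems~\ref{thm:upper} and~\ref{thm:lower} show that the number of rounds is polynomial in $d$, but they do not identify the exponent. Our constant $c(K)$ decays quickly with $K$. We do not know whether it can be made independent of $K$, or whether a larger polynomial budget does reduce the exponent. We also do not know whether the cost in Theorem~\ref{thm:one} can be raised from quasi-polynomial to exponential.

The distribution $\mu_d$ is a polynomial feature expansion of independent bits, so its coordinates are strongly dependent. By the one-round learner of \citet{daniely2019}, the halfspaces on its support cannot all have an inverse polynomial margin in any feature space. It would be useful to characterize the known distributions under which a constant number of rounds is enough.

\section*{Appendix}
\appendix

\section{Proof of Theorems}

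\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{proof}
After increasing $\beta_0$ slightly, we may assume that the affine form of $f$ has no zero on the cube. On $\mathcal W$, the target is then the sign of a nonzero linear form in $v(x)$, so the choice in the third step is possible. That choice gives $\|\E\{(f'-f)v1_{\mathcal W}\}\|_2\le2\tau\sqrt\kappa$. Taking the inner product with $\beta'$ yields
\[
2\,\E\big\{|\beta'^\top v|\,1_{\{f'\ne f\}}1_{\mathcal W}\big\}\le2\tau\sqrt\kappa .
\]
Hence $\mu(\mathcal C\cap\{f'\ne f\})\le2\tau\kappa$.

By Lemma~\ref{lem:forster} and $|\beta'^\top v|\le1$,
\[
\frac1{2\kappa}\le\E\{(\beta'^\top v)^2\mid\mathcal W\}\le\mu(\mathcal C\mid\mathcal W)+\frac1{4\kappa}.
\]
Thus $\mu(\mathcal C)\ge\mu(\mathcal W)/(4\kappa)\ge\mu(\mathcal U)/\{4(d+1)\}$, and the learner stops within $R$ rounds. Its error is at most $\alpha/2+2\tau(d+1)R=\alpha$.
\end{proof}

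\subsection{Proof of Theorem~\ref{thm:lower}}

We use four lemmas, which are proved in Appendix~\ref{app:lemmas}. The first reduces the lower bound to the construction of a suitable random halfspace.

\begin{lemma}\label{lem:reduction}
Let $S=(S_1,\ldots,S_m)$ be a random element with finitely many values, let $\sigma$ be an independent uniform sign, and let $f=f_{S,\sigma}$ be a halfspace. For $r=1,\ldots,m$, let $g_r:\{0,1\}^d\to[-1,1]$ be determined by $S_1,\ldots,S_r$. Suppose that, for each $r$,
\begin{equation}\label{eq:hide}
\E|\langle\phi,f-g_r\rangle|\le\eta
\end{equation}
whenever $\phi:\{0,1\}^d\to[-1,1]$ is determined by $S_1,\ldots,S_{r-1}$ and by randomness independent of $(S,\sigma)$. Then every query learner or protocol with at most $m$ rounds has risk at least
\[
\tfrac12\,\E\,\mu(f_{S,+}\ne f_{S,-})-m\eta\cdot\cost .
\]
\end{lemma}

The other three lemmas concern a single cell, with parameters as in \eqref{eq:par}. Index its bits as $z=(z_{ibj})$, where $1\le i\le k$, $0\le b<B$ and $1\le j\le\ell$. For a \emph{key} $s=(s_{ibj})$, a binary array of the same shape, define $q=(q_1,\ldots,q_k)\in\mathbb Z^k$ by
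\[
q_i(s,z)=\sum_{b=0}^{B-1}2^b\Big(\sum_{j=1}^\ell s_{ibj}z_{ibj}-\frac\ell4\Big).
\]

\begin{lemma}\label{lem:pattern}
There is $h:\mathbb Z^k\to\{-1,0,1\}$, supported in $[-w,w]^k$, such that $h(0)\ne0$ and $\|h\circ q\|\le2^{-Bt/32}$.
\end{lemma}

\begin{lemma}\label{lem:poly}
There are a set $\mathcal E\subset\mathbb Z^k$ containing $\{v\in\mathbb Z^k:\|v\|_1\le t\}$, and polynomials $P$ and $U$ of degrees at most $4t+2$ and $2t$, such that
\[
P=0\ \text{ and }\ U=h\ \text{ on }\mathcal E,\qquad P>0\ \text{ on }\mathbb Z^k\setminus\mathcal E.
\]
In particular, $h$ vanishes outside $\mathcal E$.
\end{lemma}

\begin{lemma}\label{lem:prob}
If $s$ and $z$ are independent and uniform, then $\pr(q\notin\mathcal E)\le2^ke^{-4\theta t}$ and $\pr\{h(q)\ne0\}\ge p$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\textbf{Step 1:} Choose the parameters.

Let $B\ge16$ be the least integer with $B/32\ge95K\log_2B+2$, so that $B=O(K\log K)$. We use group $B$ of $\mu_d$. As $d\to\infty$ we have $u\to\infty$ and $k+\log G=O_B(u^2)=o(t)$. Hence, for large $d$,
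\begin{equation}\label{eq:large}
3m^2G^2\le2^t,\qquad mG\,2^ke^{-4\theta t}\le e^{-2\theta t},\qquad me^{-Bt}\le e^{-2\theta t}.
\end{equation}
By \eqref{eq:dim}, the dimension is at most $2^t(10B^2)^{7t}\le B^{21t}$, so the vector fits in its group. Increasing $u$ by one multiplies $t$ by at most $9/4$. The maximality of $u$ therefore gives
\begin{equation}\label{eq:d}
d\le B^{95t}.
\end{equation}

\medskip\noindent\textbf{Step 2:} Construct the halfspace.

Give every cell an independent uniform key. Let $S_j$ and $Z_j$ collect the keys and the bits of level $j$, and let $q^{j1},\ldots,q^{jG}$ be the values of $q$ in its cells. Define
\[
P_j=\sum_{a=1}^G P(q^{ja}),\qquad U_j=\sum_{a=1}^G2^{-a}U(q^{ja}),\qquad U_0=1.
\]
For an independent uniform sign $\sigma$, let
\[
F=\sum_{j=1}^m\rho^{\,j}P_jU_{j-1}+\rho^{\,m+1}\sigma U_m,\qquad f_{S,\sigma}=\sgn(F).
\]
The keys and bits take finitely many values. We may therefore choose $\rho>0$ so small that $F$ always has the sign of the first nonzero one among these $m+1$ terms, if there is one.

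For fixed keys, each $q^{ja}$ is affine in the bits of one cell. Thus $F$ is a sum of polynomials of degree at most $6t+2\le7t$, each involving one cell or two cells of consecutive levels. Since the bits lie in $\{0,1\}$, $F$ is an affine function of the coordinates in group $B$. Hence $f=f_{S,\sigma}$ is a halfspace. The bits are themselves coordinates of $X$, so we may regard any function of the bits as a function of $X$.

\medskip\noindent\textbf{Step 3:} Describe the labels.

Let $T_j=1$ if $q^{ja}\notin\mathcal E$ for some $a$, and $T_j=0$ otherwise. Put $I_j=1-T_j$. Let $M_j$ be $I_j$ times the first nonzero value among $h(q^{j1}),\ldots,h(q^{jG})$, with $M_j=0$ if all of these values vanish. By Lemma~\ref{lem:poly}, $P_j>0$ when $T_j=1$, and $P_j=0$ otherwise. Also, $U_j$ is nonzero with sign $M_j$ whenever $M_j\ne0$.

With the conventions $M_0=1$ and $T_{m+1}=\sigma$, define
\[
g_r=\sum_{j=1}^r I_1\cdots I_{j-1}M_{j-1}T_j,\qquad r=1,\ldots,m+1.
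\]
At most one summand is nonzero, so $|g_r|\le1$. For $r\le m$, the function $g_r$ is determined by $S_1,\ldots,S_r$.

Let $\mathcal B$ be the event that, at some level, $h$ vanishes in all $G$ cells. Over the keys and the bits, Lemma~\ref{lem:prob} gives $\pr(\mathcal B)\le m(1-p)^G\le me^{-Bt}$. Suppose that $\mathcal B$ does not occur, and let $J\le m+1$ be the first index with $T_J\ne0$. Then $M_{J-1}\ne0$, the first $J-1$ terms of $F$ vanish, and the $J$th term is nonzero with sign $M_{J-1}T_J$. So $f=g_{m+1}$ outside $\mathcal B$, and
\begin{equation}\label{eq:ideal}
\E|f(X)-g_{m+1}(X)|\le2me^{-Bt}.
\end{equation}
If in addition $T_1=\cdots=T_m=0$, then $f_{S,+}\ne f_{S,-}$. By Lemma~\ref{lem:prob} and \eqref{eq:large},
\begin{equation}\label{eq:agree}
\E\,\mu_d(f_{S,+}=f_{S,-})\le mG\,2^ke^{-4\theta t}+me^{-Bt}\le2e^{-2\theta t}.
\end{equation}

\medskip\noindent\textbf{Step 4:} Verify \eqref{eq:hide}.

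Since $h$ vanishes outside $\mathcal E$,
\[
M_j=\sum_{a=1}^G h(q^{ja})\prod_{a'<a}1\{q^{ja'}\in\mathcal E,\ h(q^{ja'})=0\}\prod_{a'>a}1\{q^{ja'}\in\mathcal E\}.
\]
Each summand is a tensor product of $h\circ q$ and functions bounded by one. By Lemma~\ref{lem:pattern}, the norm of $M_j$ as a function of $(S_j,Z_j)$ satisfies $\|M_j\|\le G2^{-Bt/32}$.

Fix $r\in\{1,\ldots,m\}$, and let $\phi$ be as in Lemma~\ref{lem:reduction}. Because $I_jM_j=M_j$,
\[
\langle\phi,g_{m+1}-g_r\rangle=\sum_{j=r}^m\E_{Z_j}\{M_j(S_j,Z_j)\psi_j(Z_j)\},
\]
where
\[
\psi_j(Z_j)=\E_X\{\phi(X)I_1\cdots I_{j-1}T_{j+1}\mid Z_j\}.
\]
The function $\psi_j$ is bounded by one. It is determined by $\phi$, $\sigma$ and the keys of levels other than $j$. Since $j\ge r$, it is independent of $S_j$. The $j$th summand therefore has expected absolute value at most $\|M_j\|$. Together with \eqref{eq:ideal}, this proves \eqref{eq:hide} with
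\[
\eta=mG2^{-Bt/32}+2me^{-Bt}\le3mG2^{-Bt/32}.
\]

\medskip\noindent\textbf{Step 5:} Conclude.

By \eqref{eq:large}, \eqref{eq:d} and the choice of $B$,
\begin{equation}\label{eq:small}
m\eta d^K\le2^{t(1-B/32+95K\log_2B)}\le2^{-t}.
\end{equation}
By Lemma~\ref{lem:reduction} and \eqref{eq:agree}, every learner with at most $m$ rounds and cost at most $d^K$ has risk at least
\[
\tfrac12-e^{-2\theta t}-2^{-t}\ge\tfrac12-e^{-\theta t}
\]
for large $d$. Take $c=\theta/(100\log B)$. Then \eqref{eq:d} gives $d^c\le e^{0.95\theta t}$. For large $d$, it follows that $d^c\le m$ and $e^{-\theta t}\le d^{-c}$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Use the preceding construction with $2K$ in place of $K$. Averaging over $\sigma$ in \eqref{eq:hide} with $r=1$ gives $\E|\langle\phi,f_{S,+}-f_{S,-}\rangle|\le2\eta$ for each fixed $\phi$. By \eqref{eq:small},
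\[
\E\sum_{\phi\in\Phi}|\langle\phi,f_{S,+}-f_{S,-}\rangle|\le2^{1-t}d^{-K}.
\]
By Markov's inequality and \eqref{eq:agree}, the pair $f_{S,+},f_{S,-}$ has both required properties with probability at least $1-2^{1-t}-2e^{-\theta t}$. This is positive for large $d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:one}}

\begin{proof}
We use group $1$ of $\mu_d$, which is built from a single cell. For large $d$, its parameters satisfy $B\ge16$, $u\ge8$ and
\[
10B^2\le\lambda^2,\qquad \ell+1\le\lambda^2,\qquad k\le2\log_2\lambda,\qquad t\ge\frac{\lambda}{70\log_2\lambda}.
\]
By \eqref{eq:dim}, the dimension is at most $\lambda^{14t}\le d^{14/30}$, so the vector fits. Moreover, $\log_2(1/p)\le4B(\log_2\lambda)^2\le\lambda/5$, so $p\ge d^{-1/5}$.

Let $S$ be a uniform key and $\sigma$ an independent uniform sign. For sufficiently small $\rho>0$, Lemma~\ref{lem:poly} shows that the halfspace $f_{S,\sigma}=\sgn\{P(q)+\rho\sigma U(q)\}$ equals $g_1+\sigma h(q)$, where $g_1=1-|h(q)|$. By Lemma~\ref{lem:pattern}, applied after averaging $\phi$ over the other groups, \eqref{eq:hide} holds with $m=1$ and $\eta=2^{-Bt/32}$. By Lemma~\ref{lem:prob}, $\E\,\mu_d(f_{S,+}\ne f_{S,-})\ge p$.

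Lemma~\ref{lem:reduction} now gives $1/d\ge p/2-\eta\cdot\cost$. Hence the cost is at least $d^{-1/5}2^{Bt/32}/4$ for large $d$. The result follows because $Bt$ is of order $\lambda^2/(\log\lambda)^3$.
\end{proof}

\section{Proof of Lemmas}\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
For $g:\{0,1\}^d\to[-1,1]$, let $\E_g$ denote expectation when $X\sim\mu$, $Y\in\{-1,1\}$ and $\E(Y\mid X)=g(X)$. For any function $L(x,y)$,
\begin{equation}\label{eq:odd}
\E_fL-\E_gL=\langle\phi_L,f-g\rangle,\qquad \phi_L(x)=\{L(x,1)-L(x,-1)\}/2.
\end{equation}
We define an ideal run in which round $r$ uses $g_r$ in place of $f$. Its first $r$ rounds will be determined by $S_1,\ldots,S_r$ and independent randomness. Given $S$, its output is then independent of $\sigma$, so its expected error is at least $\tfrac12\E\,\mu(f_{S,+}\ne f_{S,-})$. It remains to couple the ideal run with a real run so that they differ with probability at most $m\eta\cdot\cost$.

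\medskip\noindent\textbf{Case 1:} Query learners.

In round $r$, the ideal run answers a query $L$ by $\E_{g_r}L$. The real run gives the same answer if it is valid, and the exact answer otherwise. By \eqref{eq:hide}, \eqref{eq:odd} and Markov's inequality, each answer in the ideal run is invalid with probability at most $\eta/\tau$. There are at most $mQ$ queries, and the two runs agree if all these answers are valid.

\medskip\noindent\textbf{Case 2:} Protocols.

Condition on the public randomness. In the real run, a transcript of $r$ rounds has probability $\prod_i\E_fL_{ir}$. Given the earlier rounds, the messages of round $r$ are therefore independent. A speaking user $i$ sends $\zeta$ with probability $a_\zeta/a$, where
\[
L^\zeta(\xi)=L_{i,r-1}(\xi)C_{ir}(\zeta\mid\xi),\qquad a_\zeta=\E_fL^\zeta,\qquad a=\sum_\zeta a_\zeta .
\]
In the ideal run, the messages are drawn independently with probabilities $b_\zeta/b$, where $b_\zeta=\E_{g_r}L^\zeta$ and $b=\sum_\zeta b_\zeta$.

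No likelihood is identically zero along either run. Condition~\ref{cond} thus gives $b_0:=\min_\xi L_{i,r-1}(\xi)>0$ for a speaking user. Both $a$ and $b$ are at least $b_0$, so both laws are well defined. Their total variation distance satisfies
\begin{equation}\label{eq:tv}
\frac12\sum_\zeta\Big|\frac{a_\zeta}a-\frac{b_\zeta}b\Big|\le\frac1b\sum_\zeta|a_\zeta-b_\zeta|\le\frac1{b_0}\sum_\zeta|\langle\phi_{L^\zeta},f-g_r\rangle|.
\end{equation}
By Condition~\ref{cond}, $\sum_\zeta\|\phi_{L^\zeta}\|_\infty\le\Lambda b_0$. Let $\phi$ equal $\phi_{L^\zeta}/\|\phi_{L^\zeta}\|_\infty$ with probability $\|\phi_{L^\zeta}\|_\infty/(\Lambda b_0)$, and let $\phi=0$ with the remaining probability. Also set $\phi=0$ if the user is silent. When the earlier rounds come from the ideal run, \eqref{eq:hide} applies to $\phi$. The expected distance in \eqref{eq:tv} is therefore at most $\Lambda\eta$.

Couple the messages maximally for as long as the two runs agree. The probability that they first differ in round $r$ is at most the sum over users of these expected distances, which is at most $N\Lambda\eta$. Summing over $r$ completes the proof.
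\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pattern}]
\textbf{Step 1:} Find a pattern with many vanishing moments.

Let $\mathcal I=\{0,\ldots,w-1\}$. The number of multi-indices $a\in\mathbb Z_{\ge0}^k$ with $|a|<t/8$ is at most
\[
\binom{t/8+k}{k}\le\{e(w/8+1)\}^k\le(w/2)^k .
\]
For such an $a$ and a set $\mathcal A\subset\mathcal I^k$, the moment $\sum_{v\in\mathcal A}\prod_iv_i^{a_i}$ is an integer in $[0,w^t)$. The vector of all these moments thus takes at most $2^{ut(w/2)^k}$ values. Since $ut=2u^2w<w^2=2^k$, this is less than the number $2^{w^k}$ of subsets of $\mathcal I^k$. So two distinct subsets have the same moments. The difference $h_0$ of their indicators is nonzero, takes values in $\{-1,0,1\}$, and is orthogonal to every polynomial of total degree less than $t/8$.

Choose $v^0$ with $h_0(v^0)\ne0$, and set $h(v)=h_0(v+v^0)$. Then $h(0)\ne0$, and $h$ is supported in $[-w,w]^k$.

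\medskip\noindent\textbf{Step 2:} Bound the norm at high frequencies.

For real $\omega$, the function $e^{\mathrm i\omega q_1}$ is, up to a constant of modulus one, a tensor product. Its factors are the functions $e^{\mathrm i2^b\omega sz}$ of two bits $s$ and $z$, with each $b$ occurring $\ell$ times. For $|y|\le\pi$, the norm of $e^{\mathrm iysz}$ is the largest singular value of
\[
\frac12\begin{pmatrix}1&1\\1&e^{\mathrm iy}\end{pmatrix},
\]
which equals $[\{1+\cos(y/2)\}/2]^{1/2}=\cos(y/4)$. If $\pi2^{-B}\le|\omega|\le\pi$, some $b\in\{0,\ldots,B-1\}$ satisfies $\pi/2\le2^b|\omega|\le\pi$. All other factors have norm at most one, and $\cos^{12}(\pi/8)<1/2$. Hence
\begin{equation}\label{eq:high}
\|e^{\mathrm i\omega q_1}\|\le\{\cos(\pi/8)\}^\ell\le2^{-Bw},\qquad \pi2^{-B}\le|\omega|\le\pi.
\end{equation}

\medskip\noindent\textbf{Step 3:} Bound the norm of each orthogonal polynomial.

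Let $\chi_0,\ldots,\chi_{w-1}$ be the orthonormal polynomials for counting measure on $\mathcal I$, with $\deg\chi_a=a$. Extend them by zero to $\mathbb Z\setminus\mathcal I$. Then $|\chi_a|\le1$ and $\sum_j|\chi_a(j)|\le\sqrt w$. With $\hat\chi_a(\omega)=\sum_j\chi_a(j)e^{-\mathrm i\omega j}$, Fourier inversion gives, for every integer $j_0$,
\begin{equation}\label{eq:inv}
\|\chi_a(q_1+j_0)\|\le\sup_{|\omega|\le\pi}|\hat\chi_a(\omega)|\,\|e^{\mathrm i\omega q_1}\|.
\end{equation}

Suppose that $a\ge w/16$ and $|\omega|\le\pi2^{-B}$. Expand $e^{-\mathrm i\omega j}$ in a Taylor series about $j=w/2$. Since $\chi_a$ is orthogonal to all polynomials of degree less than $a$, and $a!\ge(a/e)^a$,
\[
|\hat\chi_a(\omega)|\le\sqrt w\,\frac{(|\omega|w/2)^a}{a!}\le\sqrt w\,(8e\pi2^{-B})^a\le\sqrt w\,2^{-(B-7)a}.
\]
For the other frequencies, use $|\hat\chi_a|\le\sqrt w$ and \eqref{eq:high}. Thus \eqref{eq:inv} is at most $\sqrt w\,2^{-(B-7)a}$ when $a\ge w/16$. When $a<w/16$, the norm is at most one. In both cases,
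\begin{equation}\label{eq:one}
\|\chi_a(q_1+j_0)\|\le\sqrt w\,2^{-(B-7)(a-w/16)}.
\end{equation}

\medskip\noindent\textbf{Step 4:} Combine the coordinates.

Write $h_0(v)=\sum_{a\in\mathcal I^k}c_a\prod_i\chi_{a_i}(v_i)$, an identity on all of $\mathbb Z^k$. By Step 1, $c_a=0$ when $|a|<t/8$. By Parseval's identity and the Cauchy--Schwarz inequality, $\sum_a|c_a|\le w^k$. The functions $q_1,\ldots,q_k$ depend on disjoint parts of $(s,z)$, so \eqref{eq:one} and multiplicativity give
\[
\|h\circ q\|\le w^{3k/2}\,2^{-(B-7)t/16}.
\]
Since $w\ge256$, we have $w^{3/2}\le2^{w/16}$. The right side is therefore at most $2^{-(B-8)t/16}$, which is at most $2^{-Bt/32}$ for $B\ge16$.
\end{proof}

\begin{remark}
Step 1 needs several coordinates. A nonzero sequence of length $w$ with values in $\{-1,0,1\}$ has at most $O(\sqrt w)$ vanishing moments \citep{borwein1999}. Our argument requires moments to vanish up to a fixed fraction of the interpolation degree $2t$.
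\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Enumerate the integers as $0,1,-1,2,-2,\ldots$. Let $\iota(j)$ be the position of $j$, starting from $\iota(0)=0$, so that $\iota(j)\le2|j|$. Define
\[
\mathcal E=\Big\{v\in\mathbb Z^k:\sum_i\iota(v_i)\le2t\Big\}.
\]
This set contains every integer vector with $\|v\|_1\le t$. Because $t=kw$, it contains the support of $h$.

For $a\in\mathbb Z_{\ge0}^k$, let
\[
N_a(v)=\prod_{i=1}^k\ \prod_{j:\,\iota(j)<a_i}(v_i-j).
\]
This polynomial has degree $|a|$. It is nonzero at an integer vector $v$ exactly when $a_i\le\iota(v_i)$ for all $i$. Hence $P=\sum_{|a|=2t+1}N_a^2$ vanishes on $\mathcal E$ and is positive on the rest of $\mathbb Z^k$.

The map $v\mapsto(\iota(v_1),\ldots,\iota(v_k))$ is a bijection from $\mathcal E$ to $\{a:|a|\le2t\}$. Order this set by any linear extension of the coordinatewise order. The square matrix with entries $N_a(v)$ is then triangular with nonzero diagonal. So some linear combination $U$ of the $N_a$ with $|a|\le2t$ equals $h$ on $\mathcal E$.
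\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prob}]
The products $s_{ibj}z_{ibj}$ are independent Bernoulli variables with mean $1/4$. For fixed signs $\epsilon_1,\ldots,\epsilon_k$, the sum $\sum_i\epsilon_iq_i$ has mean zero. The squared ranges of its independent summands add up to
\[
k\ell\sum_{b<B}4^b\le4Bt4^B.
\]
Hoeffding's inequality and a union bound over the signs give
\[
\pr(q\notin\mathcal E)\le\pr(\|q\|_1>t)\le2^k\exp\{-t/(2B4^B)\}=2^ke^{-4\theta t}.
\]

The integer $\ell/4$ is a mode of the binomial distribution with parameters $\ell$ and $1/4$, so it has probability at least $1/(\ell+1)$. With probability at least $(\ell+1)^{-Bk}=p$, all $Bk$ sums $\sum_js_{ibj}z_{ibj}$ equal $\ell/4$. In that case $q=0$, and so $h(q)\ne0$.
\end{proof}

\end{document}
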